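\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\slt}{\mathfrak{sl}_2}
\DeclareMathOperator{\DA}{DA}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

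\begin{document}

\title{Weight--monodromy and Beilinson's extension conjecture via homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the conjecture of Beilinson and Bloch on extending homologically trivial cycles to integral models implies the weight--monodromy conjecture over $p$-adic fields, in $\ell$-adic and in Hyodo--Kato cohomology. Under the Lefschetz standard conjecture over finite fields, the two $\ell$-adic conjectures are equivalent.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The rigid cohomology of a smooth proper family in characteristic $p$ is an overconvergent $F$-isocrystal on the base. This conjecture of Berthelot was proved by Ertl and Vezzani \cite{EV}, who realize motives monoidally and transport dualizability along the realization. Qin \cite{Qin} has since treated arbitrary coefficients.

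For degenerating families, the central problem is Deligne's weight--monodromy conjecture. In equal characteristic it is proved by spreading the cohomology out over a global curve \cite{WeilII}. Over a $p$-adic field no such argument is available. The conjecture is known there for surfaces \cite{RZ,Mok,Nak} and for complete intersections in toric varieties \cite{Sch,BKV}, among other cases, but not for general threefolds.

The height pairing of Beilinson and Bloch \cite{Bei,Blo} rests on a second conjecture about degenerations: a homologically trivial cycle should extend to a model so as to remain homologically trivial on the special fibre. This is usually regarded as a consequence of weight--monodromy and of further conjectures on cycles. We prove that it implies weight--monodromy. This falls short of an unconditional proof of either conjecture: what we establish is the relation between them.

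\subsection{The conjectures}

Let $K$ be a finite extension of $\Q_p$ and $k$ an algebraic closure of its residue field. Fix a prime $\ell$, possibly equal to $p$. For a smooth projective $k$-scheme, $H$ denotes $\ell$-adic cohomology if $\ell\ne p$, and rational crystalline cohomology if $\ell=p$. For a smooth projective $K$-scheme, it denotes geometric $\ell$-adic, resp.\ Hyodo--Kato cohomology. We trivialize Tate twists in cohomology, and all cycles have rational coefficients. \emph{Semistable} means projective, strictly semistable and of pure dimension over $\mcO_K$.

\begin{conj}[Weight--monodromy]\label{wm}
For every smooth projective $X/K$ and all $i,j\ge0$, the monodromy operator induces an isomorphism $N^j\colon\gr^W_{i+j}H^i(X)\to\gr^W_{i-j}H^i(X)$.
\end{conj}

Let $\mcX$ be semistable, with generic fibre $X$. We say that $z\in\CH^n(X)$ \emph{extends trivially} if it lifts to a class in $\CH^n(\mcX)$ whose restriction to each component $Y_i$ of the geometric special fibre vanishes in $H^{2n}(Y_i)$.

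\begin{conj}[Beilinson, Bloch]\label{bb}
For every semistable $\mcX$, every homologically trivial cycle on $X$ extends trivially.
\end{conj}

The formulation in \cite[\S2.2]{Bei} asks for vanishing on the whole special fibre, which is stronger. The present one is that of \cite{Zha}, and for $\ell=p$ it is its crystalline analogue.

The closest earlier results deduce each conjecture from positivity on the strata of the special fibre. M.~Saito \cite{MSa} does this for Conjecture~\ref{wm}. Zhang \cite{Zha}, building on Bloch--Gillet--Soul\'e and K\"unnemann \cite{BGS,Kun}, deduces Conjecture~\ref{bb} from the standard conjectures of Lefschetz and Hodge type.

\subsection{The main result}

We prove the following (see Corollaries~\ref{main} and~\ref{converse}). Both conjectures are understood over all finite extensions of $\Q_p$.

\begin{thm*}
For every $\ell$, including $\ell=p$, Conjecture~\ref{bb} implies Conjecture~\ref{wm}. If $\ell\ne p$ and the Lefschetz standard conjecture holds over $k$, the two conjectures are equivalent.
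\end{thm*}

The first assertion assumes no standard conjecture, no case of the Tate conjecture and no semisimplicity of Frobenius. For a given variety it involves only one cycle (Proposition~\ref{criterion}).

\begin{prop*}
Let $X$ have a semistable model, and let $b_+$, $b_-$ be the sums of its even and of its odd Betti numbers. Put $M=(b_++1)(b_-+1)$, and let $\chi$ be the character of $\mathfrak S_M$ attached to the rectangle with $b_++1$ rows and $b_-+1$ columns. The combination of graphs of permutations
$$z_X=\sum_{\sigma\in\mathfrak S_M}\chi(\sigma)\,[\Gamma_\sigma]\in\CH(X^M\times X^M)$$
is homologically trivial. If it extends trivially to a semistable model of $X^{2M}$, then $X$ satisfies weight--monodromy.
\end{prop*}

\subsection{Why motives?}

Over $\mathbb C$, weight--monodromy follows from a Laplacian on the first page of the weight spectral sequence \cite{GN}. The Hodge--Riemann relations serve to show that its generalized kernel is no larger than the cohomology. We do not have these relations for $H$. We therefore specialize $H$ to another Weil cohomology $H^\natural$, for which hard Lefschetz forces enough of them to hold.

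Ranks can drop under specialization, so the weight spectral sequence formed with $H^\natural$ might have too large a second page. Motives let us control its size: it is a direct factor of the value on $X$ of a monoidal functor, so a vanishing Schur functor bounds its dimension. Conjecture~\ref{bb} provides that vanishing. The idea of combining Schur functors with nearby motives is Ayoub's \cite{AyC}, and the description of weight spectral sequences by weight complexes follows Binda--Gallauer--Vezzani \cite{BGV}.

\subsection{Organization of the paper}

Section~\ref{s2} takes place over $k$ and constructs $H^\natural$. Section~\ref{s3} applies it to semistable schemes and proves the first half of the theorem. The converse is proved in Appendix~\ref{app}.

\section{The anisotropic realization}\label{s2}

A \emph{polarized variety} is a smooth projective $k$-scheme with an ample $\Q$-divisor class. Products carry the sum of the polarizations. The theory $H$ satisfies weak and hard Lefschetz, and its K\"unneth projectors are algebraic \cite{WeilII,KM}.

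\subsection{Hodge--Riemann forms}

Let $G$ be any Weil cohomology satisfying hard Lefschetz. For a polarized variety $Y$, the Lefschetz operator $L$ extends to an action of $\slt$ on $G(Y)$, with lowering operator $\Lambda$. The primitive classes are those killed by $\Lambda$. If $a$ is primitive of degree $\dim Y-n$, the Weyl element acts by
$$w(L^ja/j!)=(-1)^jL^{n-j}a/(n-j)!.$$

\begin{dfn}
For $a,b\in G^i(Y)$ we put $(a,b)=(-1)^{i(i-1)/2}\int_Y a\cdot w(b)$. Different degrees are declared orthogonal. We write $f^\dagger$ for the adjoint of a parity-preserving map $f$.
\end{dfn}

\begin{rmk}\label{forms}
The following facts are direct computations.
\begin{enumerate}
\item The form is nondegenerate, $(-1)^i$-symmetric on $G^i$, and multiplicative for external products. The operator $w$ is an isometry and $L^\dagger=\Lambda$.
\item The Lefschetz decomposition is orthogonal. If $a$ is primitive of degree $2r=\dim Y-n$ and $0\le j\le n$, then $(L^ja,L^ja)$ is a positive rational multiple of $(-1)^r\int a\cdot L^na$.
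\item For a smooth divisor with the induced polarization, the restriction $\rho$ and the Gysin map $\gamma$ satisfy $\rho^\dagger=w^{-1}\gamma w$ and $\gamma^\dagger=-w^{-1}\rho w$.
\item If an even class $u\in G(Y\times Y')$ induces the map $f$, then $(u,u)=\Tr(f^\dagger f)$, where $\Tr$ is the ordinary trace.
\end{enumerate}
For (4), write $u=\sum a_i\boxtimes b_i$. Up to composition with an isometry, $f$ is $x\mapsto\sum(a_i,x)b_i$, and both sides equal $\sum(a_i,a_j)(b_i,b_j)$.
\end{rmk}

\begin{dfn}
Let $X=X_1\times\dots\times X_s$ be a product of connected polarized varieties, with $s\geq 0$. Consider the $\Q$-algebra of operators on $G(X)$ generated by the Lefschetz operators and K\"unneth projectors of the factors, and by the permutations of equal factors. The corresponding classes in $G(X\times X)$ are called \emph{tautological}.
\end{dfn}

Tautological classes are stable under external products and under multiplication by the polarization.

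\begin{prop}\label{taut}
If $\tau$ is a nonzero tautological class, then $(\tau,\tau)\in\Q_{>0}$. Whether an expression in the generators vanishes depends only on the Betti numbers of the $X_i$.
\end{prop}

\begin{proof}
Choose a rational form $V_i$ of the graded $\slt$-module $G(X_i)$, the same for equal factors. Give it a positive definite inner product for which the grading is orthogonal and $\Lambda$ is adjoint to $L$. The operator $f$ attached to $\tau$ is defined on $\bigotimes V_i$, which proves the second claim. Its adjoint is the same for this inner product as for $(\ ,\ )$: both adjunctions exchange $L$ and $\Lambda$, fix the projectors and invert the permutations. Hence $\Tr(f^\dagger f)$ is a positive rational number.
\end{proof}

\subsection{Quasi-algebraic classes}

We use a variant of Andr\'e's motivated cycles \cite{And}, in which the denominators are explicit.

\begin{dfn}
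A class $u\in H^{2r}(Y)$ is \emph{quasi-algebraic} if $\tau\boxtimes u$ is algebraic for some nonzero homogeneous tautological class $\tau$. We let $A(Y)$ be the sum over $r$ of the spaces of such classes, and $R=A(\operatorname{Spec}k)$.
\end{dfn}

The spaces $A(Y)$ contain the algebraic classes, and they are stable under products, pull-backs and push-forwards. In particular, $R$ is a subring of the coefficient field of $H$.

\begin{prop}
The inverses of the hard Lefschetz isomorphisms, the operators $\Lambda$ and $w$, and the projectors of the Lefschetz decomposition are quasi-algebraic.
\end{prop}

\begin{proof}
We may take $Y$ connected. Let $\phi\colon V\to V'$ be a hard Lefschetz isomorphism between cohomology groups of dimension $b$. By Cramer's rule, $\bigwedge^b\phi\otimes\phi^{-1}$ is the map
$$v_1\wedge\dots\wedge v_b\otimes v'\longmapsto\sum_i\phi v_1\wedge\dots\wedge\phi v_{i-1}\wedge v'\wedge\phi v_{i+1}\wedge\dots\wedge\phi v_b\otimes v_i.$$
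It is built from $L$, K\"unneth projectors and permutations, so it is algebraic. Since $\bigwedge^b\phi$ is a nonzero tautological operator, $\phi^{-1}$ is quasi-algebraic. The remaining operators are rational noncommutative polynomials in these inverses, $L$ and the K\"unneth projectors \cite[\S1.4]{Kle}.
\end{proof}

Fix a maximal ideal of $R$, with residue field $F$. Form the rigid tensor category of motives for quasi-algebraic correspondences, extend scalars from $R$ to $F$, and split idempotents. In this category $\End(\one)=F$. The K\"unneth summand of $Y$ of degree $i$ has dimension $(-1)^ib_i(Y)$, and is killed by an exterior power for $i$ even and by a symmetric power for $i$ odd.

By \cite[Th\'eor\`eme 9.2.2]{AK}, the quotient by the negligible morphisms is abelian semisimple. After the usual change of signs in the commutativity constraint, it has a fibre functor over an algebraically closed field $F'\supset F$ \cite[Th\'eor\`eme 7.1]{DTan}.

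\begin{dfn}
We let $H^\natural$ be the resulting Weil cohomology, and $A^\natural(Y)\subset H^\natural(Y)$ the image of $A(Y)$.
\end{dfn}

\begin{rmk}\label{nat}
Every identity between quasi-algebraic correspondences in $H$ remains true in $H^\natural$, and their traces are reduced along $R\to F$. Thus $H^\natural$ has the same Betti numbers as $H$ and satisfies hard Lefschetz for every polarized variety. Since negligible morphisms have been killed and $w$ preserves $A^\natural(Y)$, the form $(\ ,\ )$ restricts to a nondegenerate symmetric $F$-valued form on the $F$-vector space $A^\natural(Y)$.
\end{rmk}

\subsection{Anisotropy}

As in the work of Bloch and Gieseker \cite{BG}, we extract positivity from hard Lefschetz on projective bundles.

\begin{prop}\label{aniso}
If $u\in A^\natural(Y)$ is nonzero, then $(u,u)\ne0$.
\end{prop}

\begin{proof}
We work in $H^\natural$. A nondegenerate isotropic form represents $-1$, so it suffices to show that $(u,u)=-1$ is impossible. Starting from such a class, we construct a polarized variety violating hard Lefschetz.

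Let $S$ be a smooth cubic surface, polarized by $-K_S$. Its primitive divisor classes form a negative definite rational quadratic space of rank $6$. By Hasse--Minkowski, $(y,y)=-y^2$ takes every positive rational value on this space.

{\it Step 1:} We reduce to $Y$ connected and $u$ primitive and homogeneous of positive degree.

Let $\Sigma\subset F$ be the set of norms of such classes. Replacing a primitive class $u$ by $u\boxtimes y$ raises its degree by $2$ and multiplies its norm by an arbitrary positive rational. If $u$ and $u'$ are primitive of the same positive degree, then $u\boxtimes1+1\boxtimes u'$ is primitive, and its norm is a combination of $(u,u)$ and $(u',u')$ with positive rational coefficients. Hence $\Sigma$ is stable under positive rational combinations. Decomposing our class into connected components and Lefschetz components gives $-1\in\Sigma$.

{\it Step 2:} We construct an algebraic class with an imaginary eigenvalue.

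Choose a nonzero homogeneous tautological $\tau$, on a variety that we call $X$, with $\tau\boxtimes u$ algebraic. It is nonzero in $H^\natural$ by Proposition~\ref{taut}. After multiplying it by a power of $L$, we may assume $L\tau=0$. Then $\tau=L^{\dim X-\deg a}a$ for a primitive class $a$ of even degree, and $(a,a)\in\Q_{>0}$. Taking external products of $a$ or of $u$ with classes $y$ of norm $1$, we arrange that both have degree $2r>0$.

Let $Z=X\times Y$, with polarization $h$, and $n=\dim Z-2r>0$. Put
$$\alpha_1=a\boxtimes1,\qquad\alpha_2=1\boxtimes u,\qquad z=L^{\dim X-2r}a\boxtimes L^{\dim Y-2r}u.$$
The class $z$ is algebraic of codimension $n$, and $hz=0$, $h^{n+1}\alpha_i=0$. Both $z\alpha_1$ and $h^n\alpha_2$ are multiples of $[\mathrm{pt}]\boxtimes L^{\dim Y-2r}u$, and symmetrically. By Remark~\ref{forms}(2),
$$z\alpha_1=\kappa_1h^n\alpha_2,\qquad z\alpha_2=\kappa_2h^n\alpha_1,$$
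where $\kappa_1$ and $\kappa_2$ are positive rational multiples of $(-1)^r(a,a)$ and $(-1)^r(u,u)$. So $\kappa_1\kappa_2\in\Q_{<0}$. Choose a square root $\lambda\in F'$ of it, and embed $\Q(\lambda)$ in $\mathbb C$. The nonzero classes $\alpha_\pm=\pm\lambda\alpha_1+\kappa_1\alpha_2$ satisfy
$$z\alpha_\pm=\pm\lambda h^n\alpha_\pm.$$

{\it Step 3:} We turn $z$ into a Chern class.

There are vector bundles with $\ch\mcE_1-\ch\mcE_2=cz$ for an integer $c>0$. Choose an ample line bundle $\mcO(1)$ with class proportional to $h$, and an exact sequence $0\to\mcE_3\to\mcO(-j)^{e}\to\mcE_2\to0$ with $e>0$. As $hz=0$, the bundle $\mcE=(\mcE_1\oplus\mcE_3)(j)$ has Chern character $e+cz$.

Let $\pi\colon P\to Z$ be the projective bundle of rank one quotients of $\mcE$, with tautological class $\xi$. Put $\nu=n+e-1=\dim P-2r$. The Chern classes of $\mcE$ are polynomials in $z$. Therefore the space $\bigoplus_{j<e}F'[h]\,\xi^j\alpha_\pm$ is stable under $h$ and $\xi$. Its top degree is $2r+2\nu$, and in that degree it is spanned by $\beta_\pm=h^n\xi^{e-1}\alpha_\pm$. The identity
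$$\sum_{j\ge0}\pi_*\xi^{e-1+j}=\exp\Big(\sum_{j\geq1}(j-1)!\,\ch_j\mcE\Big)=\exp\big((n-1)!\,cz\big)$$
now gives
\begin{equation}\label{vol}
(\xi+th)^\nu\alpha_\pm=f_\pm(t)\,\beta_\pm,\qquad f_\pm(t)=\tbinom\nu n t^n\pm(n-1)!\,c\lambda.
\end{equation}

{\it Step 4:} We make an oscillating integral vanish exactly.

Fix a rational $t>1$ with $\xi+(t-1)h$ ample. The number $\theta=\operatorname{Im}(f_+'(t)/f_+(t))$ is nonzero. For a rational $\delta\in(0,1)$ and an integer $m>0$, set
$$g(s)=\frac{f_+(t+\delta s)\,f_-(t-\delta s)}{f_+(t)f_-(t)},\qquad I_j=\int_{-1}^1s^jg(s)^m\,ds.$$
We have $g\in\Q(\lambda)[s]$ and $g(-s)=\overline{g(s)}$ for real $s$. Thus $I_0$ and $I_2$ are rational.

Take $\delta=x/m$, with $x>0$ rational, and let $m\to\infty$. Then $g(s)^m$ tends uniformly to $\exp(2\sqrt{-1}\,\theta xs)$ on $[-1,1]$. With $v=2|\theta|x$, we get
$$I_0\to\frac{2\sin v}{v},\qquad I_2\to\int_{-1}^1s^2\cos(vs)\,ds.$$
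At $v=\pi$ these limits are $0$ and $-4/\pi^2$. Taking $v$ slightly larger than $\pi$ and then $m$ large, we make $\varepsilon=I_0/I_2$ a positive rational number as small as we wish.

Choose a primitive divisor class $y$ on $S$ with $y^2=-3\varepsilon$. For $\varepsilon$ small, both $-K_S\pm y$ are ample. We have
\begin{equation}\label{zero}
(-K_S+sy)^2=3(1-\varepsilon s^2),\qquad\int_{-1}^1g(s)^m(1-\varepsilon s^2)\,ds=0.
\end{equation}

{\it Step 5:} We contradict hard Lefschetz.

On $V=P^m\times P^m\times S$, let $D(s)$ be the sum of the classes $\xi+(t+\delta s)h$ on the first $m$ factors, $\xi+(t-\delta s)h$ on the next $m$, and $-K_S+sy$ on the last. It depends affinely on $s$, and $D_\pm=D(\pm1)$ are ample. Put
$$\alpha=\alpha_+^{\boxtimes m}\boxtimes\alpha_-^{\boxtimes m}\boxtimes1\neq0,\qquad q=2m\nu+2=\dim V-\deg\alpha.$$
By Step 3, every monomial of degree $q+1$ in $D_\pm$ kills $\alpha$. By \eqref{vol}, $D(s)^q\alpha$ equals $g(s)^m(1-\varepsilon s^2)$ times a class independent of $s$.

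Choose an integer $c'>0$ making $c'D_\pm$ integral, and let $T=\P(\mcO(c'D_+)\oplus\mcO(c'D_-))$. The class $\zeta=c_1(\mcO_T(1))/c'$ is ample, and $(\zeta-D_+)(\zeta-D_-)=0$. Write
$$\sigma_j=\sum_{i=0}^jD_+^iD_-^{j-i}=\frac{j+1}2\int_{-1}^1D(s)^j\,ds.$$
Then $\zeta^{q+1}=\zeta\sigma_q-D_+D_-\sigma_{q-1}$. The second term kills $\alpha$ for degree reasons, and the first does by \eqref{zero}. So $\zeta^{q+1}\alpha=0$, although $q+1=\dim T-\deg\alpha$. This contradicts Remark~\ref{nat}.
\end{proof}

\begin{cor}\label{nil}
A self-adjoint nilpotent endomorphism of $H^\natural(Y)$ induced by a class in $A^\natural(Y\times Y)$ is zero.
\end{cor}

\begin{proof}
Otherwise some nonzero power $f$ of it has $f^\dagger f=f^2=0$. This contradicts Proposition~\ref{aniso} and Remark~\ref{forms}(4).
\end{proof}

\section{Limit cohomology}\label{s3}

Let $\mcX$ be semistable of relative dimension $d$, with an ample line bundle. Let $Y=\bigcup Y_i$ be its geometric special fibre, and put $Y_I=\bigcap_{i\in I}Y_i$ for $I\ne\emptyset$.

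\subsection{The Laplacian}

For $G=H$ or $H^\natural$, put
$$C(G)=G\Big(\coprod_IY_I\times\P^{|I|-1}\Big).$$
Let $L$ be the Lefschetz operator of the first factors and $N$ that of the second. They give an action of $\slt\times\slt$. If $|I|=m+1$, we say that $G^s(Y_I)\otimes G^{2j}(\P^m)$ has \emph{degree} $s+m$ and \emph{level} $2j-m$. The weights for the two copies of $\slt$ are the degree minus $d$, and the level.

For $J=I\sqcup\{j\}$, both $Y_J\subset Y_I$ and $\P^{|I|-1}\subset\P^{|J|-1}$ are divisors. Define
$$\partial=\sum_{J=I\sqcup\{j\}}(-1)^{\#\{i\in I\,:\,i<j\}}\,(\rho\otimes\gamma+\gamma\otimes\rho),$$
where the first term goes from the summand $I$ to the summand $J$, and the second goes back. This operator commutes with $L$ and $N$, and raises degree and level by one.

\begin{rmk}\label{wss}
After normalizing signs, $(C(H),\partial,N)$ is the first page of the weight spectral sequence of $\mcX$, with its monodromy operator. See \cite{RZ} and \cite[\S2]{TSa} for $\ell\ne p$, and \cite{Mok,Nak} for $\ell=p$. The sequence degenerates at the second page, whose part of degree $i$ and level $j$ is $\gr^W_{i-j}H^i(X)$. So weight--monodromy for $X$ says that $N^j$ is bijective from level $-j$ to level $j$ on the cohomology of $C(H)$.
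\end{rmk}

By Remark~\ref{nat}, $C(H^\natural)$ is also a complex. Let $b$ and $b^\natural$ be the total dimensions of the cohomology of $C(H)$ and of $C(H^\natural)$. Put $\Delta=\partial\partial^\dagger+\partial^\dagger\partial$, and let $\mcH\subset C(H)$ be its generalized kernel.

\begin{prop}\label{lap}
The operator $\Delta$ commutes with $\slt\times\slt$, and $b\le\dim\mcH\le b^\natural$. If $b^\natural\le b$, then $X$ satisfies weight--monodromy.
\end{prop}

\begin{proof}
The first claim is the argument of \cite{GN}. Let $V$ be the standard representation of $\slt$. The operator $\partial$ is a highest weight vector of weight $(1,1)$ in $\End C(G)$, so it generates a quotient of $V\boxtimes V$. This quotient contains $\partial^\dagger$, which equals $-w^{-1}\partial w$ by Remark~\ref{forms}(3). The anticommutator is an equivariant map
$$\Sym^2(V\boxtimes V)=(\Sym^2V\boxtimes\Sym^2V)\oplus\one\longrightarrow\End C(G).$$
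It kills the first summand because $\partial^2=0$. Its image therefore consists of invariants.

The operator $\Delta$ commutes with $\partial$ and $\partial^\dagger$ and is null-homotopic. Hence its generalized kernel computes the cohomology of $C(G)$, and $b\le\dim\mcH$.

The characteristic polynomial of $\Delta$ on $C(H)$ has coefficients in $R$, and reduces to that of $\Delta$ on $C(H^\natural)$. So $\dim\mcH$ is at most the rank of the projector $\Pi$ onto the generalized kernel in $C(H^\natural)$. This projector is a polynomial in $\Delta$ over $F$. The operator $(\partial+\partial^\dagger)\Pi$ is self-adjoint, and its square $\Delta\Pi$ is nilpotent. It vanishes by Corollary~\ref{nil}. As $\partial$ raises the degree and $\partial^\dagger$ lowers it, $\partial\Pi=0$. Thus $\Pi$ has rank $b^\natural$.

If $b^\natural\le b$, then $\partial$ vanishes on $\mcH$. The second page is then the $\slt\times\slt$-module $\mcH$, and we conclude by Remark~\ref{wss}.
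\end{proof}

\subsection{A realization for the generic fibre}

We write $\DA(S)$ for \'etale motives over $S$ with rational coefficients, and $\mathsf h(T)$ for the cohomological motive of a variety $T$. Let $i$ and $j$ be the inclusions of the special and generic fibres.

\begin{rmk}\label{ayoub}
We use the following properties of the unipotent and total nearby motive functors $\Upsilon$ and $\Psi$ \cite[\S\S10--11]{AyE}; see also \cite[\S4]{BGV}. When using $\Psi$, we first pass to the strict henselization of $\mcO_K$.
\begin{enumerate}
\item They preserve constructible, i.e.\ compact, objects and commute with projective push-forwards. There are natural maps $i^*j_*\to\Upsilon\to\Psi$. With rational coefficients, the second is split by the normalized traces of finite extensions of $K$.
\item We have $\Upsilon\one=\varinjlim i^*j_*\mathrm{Log}_n$, where each $\mathrm{Log}_n$ is an iterated extension of Tate objects. For $\ell'\ne p$, the $\ell'$-adic realization of $\Upsilon\one$ is the unipotent part of $R\Psi\Q_{\ell'}$. In the semistable case this is all of $R\Psi\Q_{\ell'}$.
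\item Over the base, $\Psi\colon\DA(K)\to\DA(k)$ is symmetric monoidal.
\end{enumerate}
The weight complex functor, from constructible motives over $k$ to the bounded homotopy category of Chow motives, is exact and symmetric monoidal \cite{Bon,Aok}.
\end{rmk}

\begin{dfn}
For a constructible motive $M$ over $k$, let $\omega(M)$ be the cohomology of the complex obtained by applying $H^\natural$ to its weight complex, graded by total parity. This is a symmetric monoidal functor to super vector spaces over $F'$.
\end{dfn}

\begin{prop}\label{ident}
We have $\dim\omega(\Upsilon\mathsf h(X))=b^\natural$. In particular, $b^\natural\le\dim\omega(\Psi\mathsf h(X))$.
\end{prop}

\begin{proof}
We compute the weight complex of $\Upsilon\one$ on the special fibre. We work over a finite field over which all connected components $Z$ of the $Y_I$ are defined.

{\it Step 1:} Put $P_{Z,n}=\one_Z(n)[2n]\in\DA(Y)$, and call $\dim Z-2n$ its \emph{height}. These objects lie in the heart of the Chow weight structure \cite{Heb}. By purity,
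$$\Hom(P_{Z,n},P_{Z',n'})=\CH_{\dim Z'-n'+n}(Z\cap Z').$$
A nonzero morphism therefore lowers the height by at least $\dim Z+\dim Z'-2\dim(Z\cap Z')$. If it preserves the height, it is a rational multiple of an identity. If it lowers the height by one, it is a rational multiple of the restriction or Gysin map of a divisor.

It follows that the finite sums of the $P_{Z,n}$ form an idempotent complete category. The triangulated subcategory $\mathcal T$ that they generate is thick, and they form the heart of a bounded weight structure on it \cite[\S\S4.3, 5.2]{Bon}. By absolute purity and Mayer--Vietoris, $i^*j_*\one\in\mathcal T$. By Remark~\ref{ayoub}(1),(2), $\Upsilon\one$ is a retract of some $i^*j_*\mathrm{Log}_n$, so it also lies in $\mathcal T$.

Choose a weight Postnikov tower for $\Upsilon\one$ in $\mathcal T$, with graded pieces $P^a[-a]$. By cancelling the invertible components of the differential of $P^\bullet$, we may assume that every nonzero component strictly lowers the height.

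{\it Step 2:} Apply the $\ell'$-adic realization $\mathcal R$, for a prime $\ell'\ne p$. The tower gives a spectral sequence
$$E_1^{a,q}={}^p\mathcal H^q(\mathcal RP^a)\Longrightarrow{}^p\mathcal H^{a+q}(R\Psi\Q_{\ell'}).$$
The term $E_1^{a,q}$ comes from the summands of height $q$, and is pure of weight $q$. The first differential vanishes by our choice of tower, and the later ones vanish by weights. As $R\Psi\Q_{\ell'}[d]$ is perverse, every summand of $P^a$ has height $d-a$. So the components of the differential are rational multiples of restriction and Gysin maps. Moreover, the tower realizes to the weight filtration of this perverse sheaf, up to shift.

The graded pieces of that filtration and the boundary maps between them are computed in \cite[\S2.2]{TSa}. In our notation, $P^a$ is the sum of the $P_{Z,-n}$ with $Z$ of codimension $m$ in $Y$, $0\le n\le m$ and $m-2n=a$, each occurring once. The boundary maps are the signed restriction and Gysin maps defining $\partial$. The identification of the graded pieces is unique up to a scalar on each summand, and restriction and Gysin maps have nonzero realizations. Hence, after rescaling the summands by elements of $\Q_{\ell'}^\times$, the differential of $P^\bullet$ is given by the formula for $\partial$.

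{\it Step 3:} Pushing the tower forward to $\operatorname{Spec}k$ gives a weight complex of $\Upsilon\mathsf h(X)$. By Step 2, its image under $H^\natural$ becomes isomorphic to $C(H^\natural)$ over a field containing $F'$ and $\Q_{\ell'}$. This proves the equality. The inequality follows from Remark~\ref{ayoub}(1).
\end{proof}

\begin{prop}\label{kill}
Let $\mcW$ be semistable, with generic fibre $W$, and suppose that $z\in\CH^n(W)$ extends trivially. Then $\omega\Psi$ kills the morphism $z\colon\one\to\mathsf h(W)(n)[2n]$.
\end{prop}

\begin{proof}
Let $f$ be the structural map of $\mcW$. Since $\mcW$ is regular, the given extension defines a morphism $\tilde z\colon\one\to f_*\one(n)[2n]$ in $\DA(\mcO_K)$. Apply the natural transformation $i^*\to i^*j_*j^*\to\Psi j^*$, which is invertible on $\one$. We find that $\Psi(z)$ factors through
$$i^*\tilde z\colon\one\to\mathsf h(\mcW_k)(n)[2n].$$
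If the $W_a$ are the components of $\mcW_k$, the weight complex of $\mathsf h(\mcW_k)$ is the \v Cech complex $\bigoplus\mathsf h(W_a)\to\bigoplus\mathsf h(W_a\cap W_{a'})\to\cdots$, starting in degree $0$. On weight complexes, $i^*\tilde z$ is thus given by the cycles $\tilde z|_{W_a}$. They vanish in $H$, hence in $H^\natural$.
\end{proof}

\subsection{The weight--monodromy conjecture}

We return to the cycle $z_X$ of the introduction.

\begin{prop}\label{criterion}
The cycle $z_X$ is homologically trivial. If it extends trivially to a semistable model of $X^{2M}$, then $X$ satisfies weight--monodromy.
\end{prop}

\begin{proof}
Let $e=\sum\chi(\sigma)\sigma$, and let $V$ be a super vector space of dimension $(m_+|m_-)$ in characteristic zero. By \cite[Corollaire 1.9]{DTen}, $e$ kills $V^{\otimes M}$ if and only if $m_+\le b_+$ and $m_-\le b_-$. Taking $V=H(X)$ proves the first claim.

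Under duality, $z_X$ corresponds to the endomorphism $e$ of $\mathsf h(X)^{\otimes M}$. If $z_X$ extends trivially, then the symmetric monoidal functor $\omega\Psi$ kills this endomorphism, by Proposition~\ref{kill}. Taking $V=\omega\Psi\mathsf h(X)$ and using Proposition~\ref{ident}, we obtain
$$b^\natural\le\dim V\le b_++b_-=b.$$
We conclude by Proposition~\ref{lap}.
\end{proof}

\begin{cor}\label{main}
Conjecture~\ref{bb} implies Conjecture~\ref{wm}.
\end{cor}

\begin{proof}
Weight--monodromy is insensitive to finite extensions of $K$ and passes to direct summands. By de Jong's alterations \cite{dJ}, we may therefore assume that $X$ has a semistable model. Then so do all its powers \cite{Har}, and Proposition~\ref{criterion} applies.
\end{proof}

\appendix

\section{The converse implication}\label{app}

Throughout the appendix, we take $\ell\ne p$ and assume the Lefschetz standard conjecture over $k$. Then $w$ is algebraic. Pairing $\tau\boxtimes u$ with $w\tau$ and using Proposition~\ref{taut} shows that quasi-algebraic classes are algebraic. In particular $R=F=\Q$, and $\Delta$ has the same characteristic polynomial for $H$ and $H^\natural$ in each degree. By the proof of Proposition~\ref{lap}, the part $\mcH^i$ of $\mcH$ of degree $i$ has the same dimension as the $i$-th cohomology of $C(H^\natural)$.

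Let $\Lambda_N$ be the lowering operator attached to $N$, and put $\partial'=[\Lambda_N,\partial]$. Then $[N,\partial']=\partial$ and $[L,\partial^\dagger]=\pm\partial'$. By the proof of Proposition~\ref{lap}, the anticommutators among $\partial,\partial',\partial^\dagger,\partial'^\dagger$ are invariant. So they vanish, except for
$$\partial\partial^\dagger+\partial^\dagger\partial=\partial'\partial'^\dagger+\partial'^\dagger\partial'=\Delta.$$
The first equality here follows by conjugating with the Weyl element of $N$.

\begin{prop}\label{harm}
If Conjecture~\ref{wm} holds, then $\partial$ vanishes on $\mcH$ for every semistable $\mcX$.
\end{prop}

\begin{proof}
We use induction on $d$, the case $d=0$ being clear.

{\it Step 1:} After an unramified extension, choose a semistable ample divisor $\mcX'\subset\mcX$ transversal to the strata \cite{JS}. The theory $H^\natural$ satisfies weak Lefschetz, since it satisfies hard Lefschetz and has the Betti numbers of $H$. For both theories, restriction from $\mcX$ to $\mcX'$ is therefore bijective on $C(G)$ in degrees $\le d-2$ and injective in degree $d-1$.

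By induction, $\dim\mcH^i=b_i(X)$ for $i\le d-2$. Both sides are symmetric under $i\mapsto2d-i$. So the only differentials on $\mcH$ that can be nonzero are $\mcH^{d-1}\to\mcH^d\to\mcH^{d+1}$. By the same symmetry, it suffices to show that the first one vanishes.

{\it Step 2:} Let $B\subset\mcH^{d-1}$ be its kernel, so that $B=\gr^WH^{d-1}(X)$. By weight--monodromy, $B$ is stable under $\Lambda_N$. Thus $\partial'$ kills $B$, and so does $\Delta$, which equals $\partial^\dagger\partial$ on $\mcH^{d-1}$.

Suppose that $Q=\mcH^{d-1}/B$ is nonzero. The kernel of the nilpotent operator $\Delta$ on $Q$ is a nonzero $\slt$-module. Let $a\in\mcH^{d-1}$ lift a nonzero vector of this kernel of the lowest level $-j$. Then $N^ja\notin B$ and $N^{j+1}a\in B$.

The relation $\partial'=\pm[L,\partial^\dagger]$ and Step 1 give $\partial\partial'a=\pm L\Delta a$. Now $\Delta a\in B$, and $L$ is injective on $\gr^WH^{d-1}(X)$ by hard Lefschetz for $X$. Hence $\Delta a=0$, and $c=\partial'a$ is a cocycle of level $-j-1$. Moreover
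\begin{equation}\label{last}
N^{j+1}c=\partial'N^{j+1}a+(j+1)\,\partial N^ja=(j+1)\,\partial N^ja.
\end{equation}
By weight--monodromy in degree $d$, we have $c=\partial a'$ with $a'\in\mcH^{d-1}$ of level $-j-2$. Then
$$\Delta a'=\partial^\dagger\partial'a=-\partial'\partial^\dagger a=0,$$
since $\partial$, and hence $\partial'$, vanishes on $\mcH^{d-2}$. The choice of $j$ forces $a'\in B$, so $c=0$. By \eqref{last} we get $N^ja\in B$, a contradiction.
\end{proof}

The last step is a $\partial\bar\partial$-argument in the manner of \cite{BGS,Kun}.

\begin{cor}\label{converse}
If $\ell\ne p$ and the Lefschetz standard conjecture holds over $k$, then Conjecture~\ref{wm} implies Conjecture~\ref{bb}.
\end{cor}

\begin{proof}
Let $z\in\CH^n(X)$ be homologically trivial, and $\tilde z$ any extension to $\mcX$. Consider $c=(\tilde z|_{Y_i})_i\in\bigoplus H^{2n}(Y_i)$. The space $\bigoplus H(Y_i)\subset C(H)$ is exactly the space of invariants under the $\slt$ of $N$. As $\partial c=0$, we also have $\partial'c=0$. The class of $c$ on the second page is the image of $z$ in $\gr^W_{2n}H^{2n}(X)$ \cite[\S2]{TSa}, which is zero. By Proposition~\ref{harm}, $c$ has no component in $\mcH$.

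Let $\mathcal G$ be zero on $\mcH$ and inverse to $\Delta$ on the complementary summand. It is a rational polynomial in $\Delta$. We have $c=\partial\partial^\dagger\mathcal Gc=\partial'\partial'^\dagger\mathcal Gc$, and therefore
$$c=\partial\partial'y,\qquad y=-\partial^\dagger\partial'^\dagger\mathcal G^2c.$$
The class $y$ is algebraic. The operators $\partial^\dagger,\partial'^\dagger$ anticommute and span a quotient of the standard representation of the $\slt$ of $N$, so their product is invariant. Hence $y=(y_i)\in\bigoplus H^{2n-2}(Y_i)$. On this space,
$$(\partial\partial'y)_i=\sum_{j\ne i}\gamma\big(y_i|_{Y_i\cap Y_j}-y_j|_{Y_i\cap Y_j}\big).$$
Since $\sum Y_j$ is a principal divisor, this is minus the restriction to $Y_i$ of the vertical cycle $\sum y_j$. Adding that cycle to $\tilde z$ gives an extension that vanishes in every $H^{2n}(Y_i)$, defined over a finite unramified extension of $\mcO_K$. Its Galois average is the required extension over $\mcO_K$.
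\end{proof}

\end{document}
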